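# A stable minimax theorem with applications to sample compression

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a zero-sum game of finite combinatorial dimension, a nearly optimal strategy can be described by a few of the opponent's moves. The usual proofs use random sampling, and deleting an unused move can change the description completely. We show that this instability can be avoided. For losses of pseudo-dimension $d$ and any $\varepsilon>0$, a deterministic rule retains at most $2^{(2d/\varepsilon)^{O(d)}}$ elements of any finite set of constraints and recovers an $\varepsilon$-optimal mixed strategy from them. Its choice is unchanged when other constraints are deleted, and no realizability is assumed. Consequently, every class of VC dimension $d$ has a stable sample compression scheme of size $2^{2^{O(d\log 2d)}}$. We also characterize the closed classes that have proper stable schemes, or proper consistent learners of bounded conditional mutual information. They are exactly those of finite VC dimension and finite dual Helly number. A further application is stable agnostic compression for regression in the supremum norm. The main new tool is a stable rule for choosing an undominated committee in an election.

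## 1 Introduction

A linear program is determined by a basis, and a maximum-margin classifier by its support vectors. In both cases the determining subset is small, and it is *stable*: discarding other data changes nothing. Stability has statistical value of its own. It removes the logarithmic factor from the generalization bounds for sample compression (Bousquet et al., 2020; Hanneke and Kontorovich, 2021), and it bounds the conditional mutual information (CMI) of a learner (Haghifam et al., 2021).

Without stability, small determining subsets are known to exist in great generality. Littlestone and Warmuth (1986) asked whether every class of VC dimension $d$ has a compression scheme of bounded size. Moran and Yehudayoff (2016) obtained size $2^{O(d)}$ by sampling from a minimax strategy, in the manner of Lipton and Young (1994). Cai et al. (2026) reduced this to $O(d^2\log^2d)$, and later work to $O(d^2)$; see Hanneke and Shaeiri (2026b). For proper schemes, whose output lies in the class, the optimal size is $2^{\Theta(d)}$ (Chernikov, 2026; Hanneke and Shaeiri, 2026b).

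Much less is known under stability. Stable schemes exist for halfspaces and maximum classes (Bousquet et al., 2020) and for classes of finite Littlestone dimension (see Lin, 2026). Hanneke and Shaeiri (2026a) proved a quadratic lower bound and asked whether $O(d^2)$ always suffices. An exponential lower bound due to Wu is reported in Hanneke and Shaeiri (2026b). To our knowledge, no upper bound in terms of $d$ alone has been published. For proper learning, large hollow stars obstruct both stable compression and bounded CMI (Bousquet et al., 2020; Haghifam et al., 2021), which leaves the question of whether they are the only obstruction beyond infinite VC dimension.

The difficulty is that the general constructions prove that a good subset exists but give no consistent way to choose one. Taking the first good subset in a fixed order does not work, because deleting a constraint can make an earlier subset good.

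We resolve this at the level of zero-sum games, and make three contributions.

First, we prove a stable approximate minimax theorem for bounded losses of finite pseudo-dimension. It applies to every finite set of constraints, whatever the value of the game, and has a doubly exponential size bound.

Second, we apply it to three learning problems. For binary and multiclass classification it gives an explicit upper bound on stable compression. For proper learning it gives a characterization by the VC dimension and the dual Helly number. For regression it gives stable agnostic compression in the supremum norm.

Third, we show that a constant-size undominated committee can be chosen stably in any election with finitely many voters. The certificate size does not depend on the number of candidates. This is the step that makes the whole construction stable.

Several ingredients come from earlier work. From Cai et al. (2026) we take the partition of hypotheses into cells, the comparison of hypotheses within a cell by a fixed order, and an entropy potential bounded through the Sauer–Shelah lemma. Their progress step uses a maximal lottery and linear programming duality, and we replace it with a committee argument. The existence of small undominated committees is due to Jiang et al. (2020), building on Cheng et al. (2020); see also Charikar et al. (2025). Our coordinatewise search is in the spirit of the sweeping argument of Gyárfás and Lehel (1970).

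Section 2 states the main theorem, Section 3 gives the applications, and Section 4 describes the construction. The Supplementary Material contains the proofs.

**Notation.** Write $[m]=\{1,\dots,m\}$, and let $\delta_h$ be the point mass at $h$. Logarithms are to base two. We put $\psi(t)=t\log(1/t)$ with $\psi(0)=0$. All measures have finite support. For a set $S$, the set $S^b$ consists of the sequences of length $b$ in $S$. We fix a well-ordering of every set from which a "first" element is taken.

## 2 Stable minimax framework

### 2.1 Definition

Let $\mathcal H$ be a nonempty set of hypotheses, $\mathcal Z$ a set of constraints, and $\ell:\mathcal H\times\mathcal Z\to[0,1]$ a loss. For a probability measure $\pi$ on $\mathcal H$, write $\ell(\pi,z)=\int\ell(h,z)\,d\pi(h)$. The value of a nonempty finite set $S\subseteq\mathcal Z$ is
$$
\operatorname{val}(S)=\inf_{\pi}\max_{z\in S}\ell(\pi,z).
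$$

**Definition 1.** A *selector* assigns to each finite $S\subseteq\mathcal Z$ a subset $\kappa(S)\subseteq S$. Its *size* is $\sup_S|\kappa(S)|$. It is *stable* if
$$
\kappa(S)\subseteq S'\subseteq S\quad\Longrightarrow\quad\kappa(S')=\kappa(S).
$$

This is the strong form of stability of Bousquet et al. (2020), and it is closely related to the locality axiom for violator spaces (Gärtner et al., 2008).

**Condition 1.** For some integer $d\ge1$, the family of sets $\{(z,s)\in\mathcal Z\times\mathbb R:\ell(h,z)\ge s\}$, indexed by $h\in\mathcal H$, has VC dimension at most $d$.

In other words, the loss class has pseudo-dimension at most $d$. For a loss with values in $\{0,1\}$, this is the VC dimension of the error sets.

### 2.2 Main result

**Theorem 1.** *There is an absolute constant $C$ with the following property. Suppose that Condition 1 holds, and let $0<\varepsilon\le1$. Then there are a stable selector $\kappa$ of size at most*
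$$
2^{(2d/\varepsilon)^{Cd}}
$$
*and a map $B\mapsto\pi_B$ into the probability measures on $\mathcal H$ with at most $(2d/\varepsilon)^{Cd}$ atoms, such that every nonempty finite $S\subseteq\mathcal Z$ satisfies*
$$
\max_{z\in S}\ell(\pi_{\kappa(S)},z)\le\operatorname{val}(S)+\varepsilon .
$$

**Remark 1.** The strategy depends only on the unordered set $\kappa(S)$, with no side information. The construction is deterministic but not computationally efficient. It uses well-orderings, and we make no measurability claim for uncountable $\mathcal Z$. None of the statements below needs one.

## 3 Applications

Let $\mathcal H\subseteq\mathcal Y^{\mathcal X}$ and $\mathcal Z=\mathcal X\times\mathcal Y$. A set of examples is *realizable* if some $h\in\mathcal H$ agrees with all of them. A *stable compression scheme* consists of a stable selector, defined at least on finite realizable sets, and a map that turns $\kappa(S)$ into a function agreeing with $S$. The scheme is *proper* if this function always belongs to $\mathcal H$.

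### 3.1 Classification

The *graph dimension* of $\mathcal H$ is the VC dimension of the sets $\{(x,y):h(x)\ne y\}$. For binary labels it equals the VC dimension of $\mathcal H$.

**Theorem 2.** *Every class of graph dimension at most $d$, over any label set, has a stable compression scheme of size $2^{2^{O(d\log 2d)}}$. The reconstructed function is a weighted majority vote of $2^{O(d\log 2d)}$ members of the class.*

**Remark 2.** Theorem 2 does not determine the optimal size. Together with Wu's lower bound, it places the worst case between singly and doubly exponential. The second exponential enters through the two selectors in Algorithm 1, whose sizes are exponential in the number of cells.

### 3.2 Proper learning

Let $\mathcal Y=\{0,1\}$. The *dual Helly number* of $\mathcal H$ is the least $k$ such that every unrealizable set of examples has an unrealizable subset of size at most $k$. The class is *closed* if every unrealizable set has a finite unrealizable subset (Kane et al., 2019; Bousquet et al., 2020). Every class on a finite domain is closed, and taking the pointwise closure does not change the VC dimension.

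Following Steinke and Zakynthinou (2020), take an array $\tilde z\in\mathcal Z^{n\times2}$ and a uniform $U\in\{0,1\}^n$. Let $\tilde z_U$ contain one example from each pair, chosen according to $U$. The CMI of a possibly randomized learner $A_n$ is
$$
\operatorname{CMI}(A_n)=\sup_{\tilde z}I\{A_n(\tilde z_U);U\}.
$$
The supremum includes unrealizable arrays. A learner is *consistent* if its output agrees with every realizable input.

**Theorem 3.** *For a nonempty closed binary class $\mathcal H$, the following are equivalent.*

*(a) The VC dimension and the dual Helly number are finite.*

*(b) There is a proper stable compression scheme of finite size.*

*(c) There are proper consistent learners $A_n$, $n\ge1$, with $\sup_n\operatorname{CMI}(A_n)<\infty$.*

*If the two quantities in (a) are at most $d\geq1$ and $k\geq1$, then the size in (b) can be taken to be at most $s=2^{\{2d(k+1)\}^{Cd}}$, and the CMI in (c) at most $2s$.*

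**Remark 3.** The new implications are (a)$\Rightarrow$(b) and (a)$\Rightarrow$(c). The converses adapt the hollow-star arguments of Bousquet et al. (2020), Haghifam et al. (2021) and Hanneke and Shaeiri (2026b), and are proved here for completeness. Theorem 3 concerns boundedness in $n$ for proper learners, and it does not give linear dependence on $d$. For recent work on the information complexity of unrestricted learners, see Hanneke and Wang (2026).

### 3.3 Regression in the supremum norm

Here we use Theorem 1 for games whose value is not zero.

**Theorem 4.** *Let $\mathcal F\subseteq[0,1]^{\mathcal X}$ be nonempty with pseudo-dimension at most $d$, and let $0<\varepsilon\le1$. There are a stable selector $\kappa$ of size $2^{(2d/\varepsilon)^{O(d)}}$ and a map $B\mapsto f_B\in\operatorname{conv}(\mathcal F)$ such that every nonempty finite $S\subseteq\mathcal X\times[0,1]$ satisfies*
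$$
\max_{(x,y)\in S}|f_{\kappa(S)}(x)-y|\le\inf_{f\in\mathcal F}\max_{(x,y)\in S}|f(x)-y|+\varepsilon .
$$

## 4 Constructing the selector

### 4.1 Stable committees

Consider an election whose candidates are the tuples in $S^b$. There are $m$ voters with nonnegative weights $w_1,\dots,w_m$ summing to one. Voter $\alpha$ ranks the candidates through a map $r_\alpha$ from $\mathcal Z^b$ to a linearly ordered set $\Lambda$, with ties allowed. Put $K=45^2$.

**Theorem 5.** *There is a stable selector $\kappa$ of size at most $46b\,3^m$ with the following property. For every nonempty finite $S$, there are $y_1,\dots,y_K\in\kappa(S)^b$, depending only on $\kappa(S)$, such that*
$$
\sum_{\alpha=1}^m w_\alpha\,\mathbf 1\Big\{r_\alpha(y)>\max_{j\in[K]}r_\alpha(y_j)\Big\}\le\frac12\qquad\text{for all }y\in S^b .
$$

The committee size $K$ does not depend on $m$, and this is essential. Each round below adds only $Kb$ constraints to the set that defines the cells, however many cells there are.

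We also use a simpler selector. Given a map $\tau$ from $\mathcal Z^b$ to a finite set $\mathcal T$, the *type selector* retains, for each value in $\tau(S^b)$, the entries of the first tuple in $S^b$ with that value. It is stable, has size at most $b|\mathcal T|$, and satisfies $\tau\{\kappa(S)^b\}=\tau(S^b)$.

### 4.2 Parameters and potential

Let $c_0$ be the absolute constant in Lemma A5, and let $C_0$ be a sufficiently large absolute constant. Set
$$
\rho=\frac\varepsilon3,\qquad q=\lceil1/\rho\rceil,\qquad\beta=\frac1{16K},\qquad D=C_0d\log\frac{2d}{\varepsilon},\qquad\lambda=\frac{2D}{\rho},
$$
$$
\eta=\frac{\beta\rho}{32\lambda},\qquad b=\Big\lceil\frac{c_0^2d}{\eta^2}\Big\rceil,\qquad R=\Big\lceil\frac{48D}{\beta\rho}\Big\rceil,\qquad M=(qRKb+1)^d .
$$
We work with the rounded loss $\tilde\ell=\lfloor q\ell\rfloor/q$, which satisfies $\tilde\ell\le\ell\le\tilde\ell+\rho$. For $y\in\mathcal Z^b$, let $e_y(h)$ be the average of $\tilde\ell(h,\cdot)$ over the entries of $y$.

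A *state* is a pair of finite sets $W\subseteq\mathcal Z$ and $F\subseteq\mathcal H$. The members of $F$ are called *named*. The *cells* of $W$ are the classes of hypotheses having the same rounded losses on $W$. For a cell $\alpha$, put $m_\alpha(y)=\min_{h\in\alpha}e_y(h)$.

A *weighting* $\nu$ is a probability vector indexed by the disjoint union of $F$ and the set of cells. Weight on a named hypothesis is committed to that hypothesis, while weight on a cell may still be placed anywhere in the cell. Define
$$
u(\nu)=\sum_\alpha\nu_\alpha,\qquad L_\nu(y)=\sum_{h\in F}\nu_he_y(h)+\sum_\alpha\nu_\alpha m_\alpha(y),\qquad v_S(\nu)=\max_{y\in S^b}L_\nu(y),
$$
$$
\Phi(\nu)=\sum_\alpha\psi(\nu_\alpha)+D\sum_{h\in F}\nu_h,\qquad J_S(\nu)=\Phi(\nu)-\lambda v_S(\nu).
$$
Thus $\Phi$ rewards both spreading weight over cells and committing weight to named hypotheses.

### 4.3 Algorithm

Fix a well-ordering $\prec$ of $\mathcal H$, with first element $h_0$. For $S=\varnothing$, select nothing and output $\delta_{h_0}$. Otherwise run the following algorithm, and let $\kappa(S)$ be the union of all sets selected during the run.

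**Algorithm 1.** Start with $W=F=\varnothing$. For $t=0,1,\dots,R$:

1. Apply the type selector to
$$
\tau(y)=\big((e_y(h))_{h\in F},\,(m_\alpha(y))_\alpha\big).
$$
The selected set determines the functions $v_S$ and $J_S$.

2. Choose a maximizer $\nu$ of the continuous function $J_S$ by a fixed rule, and write $u=u(\nu)$ and $v=v_S(\nu)$. If $u\le\rho$ or $t=R$, stop and output
$$
\pi=\sum_{h\in F}\nu_h\delta_h+u\,\delta_{h_0}.
$$

3. For every $y\in\mathcal Z^b$ and every cell $\alpha$, define
$$
\sigma(y)=\frac{\max\{v+\eta-L_\nu(y),0\}}{\beta u},\qquad G_\alpha(y)=\{h\in\alpha:e_y(h)\le m_\alpha(y)+\sigma(y)\}.
$$
Let $r_\alpha(y)$ be the first element of $G_\alpha(y)$. Apply Theorem 5 with the cells as voters, weights $\nu_\alpha/u$ and $\Lambda=(\mathcal H,\prec)$. This gives $y_1,\dots,y_K$.

4. Add the entries of $y_1,\dots,y_K$ to $W$. For each cell $\alpha$ used in Step 3, add $h_\alpha=\max_jr_\alpha(y_j)$ to $F$.

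The following lemma shows that each completed round makes a fixed amount of progress.

**Lemma 1.** *If Steps 3 and 4 are executed, then the maximum of $J_S$ in the new state exceeds its maximum in the old state by at least $\beta\rho/16$.*

The idea is as follows. At a small cost in loss, a fixed fraction of the uncommitted weight can be moved to hypotheses no later than $h_\alpha$. Weight that lands on $h_\alpha$ can be committed. Weight that lands strictly earlier is distinguished by the committee from most of the weight already in the cell, so the entropy increases.

# Supplementary Material

## A Technical proofs

### A.1 Composition of selectors

**Lemma A1.** *Suppose that a procedure computes $B_j=\kappa_j(S)$ for $j=1,2,\dots$. Suppose also that each stable selector $\kappa_j$, and the decision to stop, depend only on $B_1,\dots,B_{j-1}$. Then $\kappa(S)=\bigcup_jB_j$ is stable, and $\kappa(S)$ determines the sequence $(B_j)$.*

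*Proof.* Let $\kappa(S)\subseteq S'\subseteq S$. If the first $j-1$ outputs agree on $S$ and $S'$, both runs next use the same selector or both stop. Since $B_j\subseteq S'\subseteq S$, that selector returns $B_j$ on $S'$. By induction the two runs coincide. Taking $S'=\kappa(S)$ gives the last claim. $\square$

For a fixed family of tuples, the *first-witness selector* retains the entries of the first member whose entries all lie in $S$. It retains nothing if there is no such member. It is stable, because deleting other elements neither destroys that member nor creates an earlier one. The type selector is a union of first-witness selectors, so it is stable by Lemma A1.

### A.2 Proof of Theorem 5

We begin with the known existence of undominated committees, with constants chosen for a short proof. For a tuple $a$ of candidates, let $r_\alpha(a)$ denote the maximum of $r_\alpha$ over its members.

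**Lemma A2.** *For any nonempty finite set of candidates, there is a $45$-tuple $a$ of candidates such that every candidate $y$ satisfies $\sum_\alpha w_\alpha\mathbf 1\{r_\alpha(y)>r_\alpha(a)\}\le1/4$.*

*Proof.* Among $16$ independent draws from any distribution on candidates, a given draw is the strict maximum for a given voter with probability at most $1/16$. By the minimax theorem, there is therefore a random $15$-tuple $A$ such that
$$
\sum_\alpha w_\alpha\Pr\{r_\alpha(y)>r_\alpha(A)\}\le1/16\qquad\text{for every }y .
$$
Choose $\theta_\alpha$ with $\Pr\{r_\alpha(A)\le\theta_\alpha\}\ge1/2$ and $\Pr\{r_\alpha(A)\ge\theta_\alpha\}\ge1/2$. For each $y$, the voters with $r_\alpha(y)>\theta_\alpha$ then have total weight at most $1/8$.

Concatenate three independent copies of $A$ to form $a$. The voters with $r_\alpha(a)<\theta_\alpha$ have expected weight at most $1/8$, so we can fix an outcome where their weight is at most $1/8$. A voter with $r_\alpha(y)>r_\alpha(a)$ belongs to one of these two groups. $\square$

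We next replace the statement "there is an undominated committee" with a weaker statement that has small certificates both when true and when false.

For sets $U\subseteq(\mathcal Z^b)^{45}$ and $V\subseteq\mathcal Z^b$, subscripts such as $U_{\ge c}$ and $V_{>c}$ denote restriction according to the value of $r_i$, where $i$ is the current index. For finite $U,V$ and real $g$, define statements $Q_i(U,V,g)$ as follows.

- $Q_0(U,V,g)$ holds if $V=\varnothing$, or if $U\neq\varnothing$ and $g\ge0$.
- For $i\in[m]$, $Q_i(U,V,g)$ holds if there is $c\in\Lambda\cup\{-\infty\}$ such that both
$$
Q_{i-1}(U,V_{>c},g-w_i)\qquad\text{and}\qquad Q_{i-1}(U_{\ge c},V_{\le c},g)
$$
hold.

Write $\Delta_i(y,a)=\sum_{\alpha\le i}w_\alpha\mathbf 1\{r_\alpha(y)>r_\alpha(a)\}$.

**Lemma A3.**

*(i) $Q_i(U,\varnothing,g)$ always holds. A true statement $Q_i(U,V,g)$ stays true when $U$ is enlarged or $V$ is shrunk.*

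*(ii) If some $a\in U$ satisfies $\Delta_i(y,a)\le g$ for all $y\in V$, then $Q_i(U,V,g)$ holds.*

*(iii) If $Q_i(U,V,g)$ holds, then for every $y\in V$ there is $a\in U$ with $\Delta_i(y,a)\le g$.*

*Proof.* All three claims are immediate for $i=0$, and we use induction on $i$. For (i), keep the same $c$.

For (ii), take $c=r_i(a)$. Then $a\in U_{\geq c}$. We have $\Delta_{i-1}(y,a)\le g-w_i$ on $V_{>c}$ and $\Delta_{i-1}(y,a)\le g$ on $V_{\le c}$, so the induction hypothesis gives both statements.

For (iii), if $r_i(y)>c$, the first statement gives $a$ with $\Delta_{i-1}(y,a)\le g-w_i$. Otherwise the second gives $a$ with $r_i(a)\ge c\ge r_i(y)$ and $\Delta_{i-1}(y,a)\le g$. In either case $\Delta_i(y,a)\le g$. $\square$

For a family $\mathcal U$ of tuples, let $\mathcal U[S]$ consist of the members whose entries all lie in $S$.

**Lemma A4.** *Fix $\mathcal U\subseteq(\mathcal Z^b)^{45}$, $\mathcal V\subseteq\mathcal Z^b$, $0\le i\le m$ and $g\in\mathbb R$. There is a stable selector $\kappa$ of size at most $46b\,3^i$ such that, with $B=\kappa(S)$:*

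*(i) if $Q_i(\mathcal U[S],\mathcal V[S],g)$ is true, then $Q_i(\mathcal U[B],\mathcal V[S],g)$ is true;*

*(ii) if $Q_i(\mathcal U[S],\mathcal V[S],g)$ is false, then $Q_i(\mathcal U[S],\mathcal V[B],g)$ is false.*

*In particular, $Q_i(\mathcal U[S'],\mathcal V[S'],g)$ has the same truth value for all $S'$ with $B\subseteq S'\subseteq S$.*

*Proof.* The last sentence follows from (i), (ii) and Lemma A3(i). For $i=0$, take the union of the first-witness selectors for $\mathcal U$ and $\mathcal V$.

Let $i\ge1$, and put $U=\mathcal U[S]$ and $V=\mathcal V[S]$. Let $c=c(S)$ be the least element of $\{-\infty\}\cup r_i(V)$ for which
$$
Q_{i-1}(U,V_{>c},g-w_i)\quad\text{is true}. \tag{S.1}
$$
It exists because $V_{>c}$ is empty for the largest choice of $c$. By minimality,
$$
c=-\infty\qquad\text{or}\qquad Q_{i-1}(U,V_{\ge c},g-w_i)\ \text{is false}. \tag{S.2}
$$
Properties (S.1) and (S.2) determine $c$ uniquely in $\Lambda\cup\{-\infty\}$. Indeed, if $c<c'$ both had them, the inclusion $V_{\ge c'}\subseteq V_{>c}$ would contradict Lemma A3(i).

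Let $B=\kappa(S)$ be the union of the outputs on $S$ of the selectors at level $i-1$ for
$$
(\mathcal U,\mathcal V_{>c},g-w_i),\qquad(\mathcal U,\mathcal V_{\ge c},g-w_i),\qquad(\mathcal U_{\ge c},\mathcal V_{\le c},g).
$$
The second is omitted if $c=-\infty$. Then $|B|\le46b\,3^i$.

Suppose that $B\subseteq S'\subseteq S$. By induction, (S.1) and (S.2) still hold on $S'$, so $c(S')=c$. The same selectors are therefore used on $S'$, and they give the same outputs. This proves stability.

It remains to prove (i) and (ii). There are two cases.

*Suppose that $Q_{i-1}(U_{\ge c},V_{\le c},g)$ is true.* By induction and Lemma A3(i), this statement and (S.1) remain true with $\mathcal U[B]$ in place of $U$. Hence $Q_i(\mathcal U[B],V,g)$ is true, and so is $Q_i(U,V,g)$.

*Suppose that it is false.* By induction and Lemma A3(i), it remains false with $V'=\mathcal V[B]$ in place of $V$. The same holds for the statement in (S.2) when $c\neq-\infty$. Consider any threshold $c'$.

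- If $c'<c$, then $V'_{>c'}\supseteq V'_{\ge c}$, so $Q_{i-1}(U,V'_{>c'},g-w_i)$ is false.
- If $c'\ge c$, then $U_{\ge c'}\subseteq U_{\ge c}$ and $V'_{\le c'}\supseteq V'_{\le c}$, so $Q_{i-1}(U_{\ge c'},V'_{\le c'},g)$ is false.

Hence $Q_i(U,V',g)$ is false, and so is $Q_i(U,V,g)$. The two cases together give (i) and (ii). $\square$

*Proof of Theorem 5.* Use the selector of Lemma A4 with $\mathcal U=(\mathcal Z^b)^{45}$, $\mathcal V=\mathcal Z^b$, $i=m$ and $g=1/4$. Put $B=\kappa(S)$.

By Lemmas A2 and A3(ii), $Q_m(\mathcal U[S],S^b,1/4)$ holds. By Lemmas A4(i) and A3(iii), every $y\in S^b$ therefore has some $a(y)\in\mathcal U[B]$ with $\Delta_m\{y,a(y)\}\le1/4$.

Now apply Lemma A2 to the nonempty finite candidate set $\mathcal U[B]$, making the choice by a fixed rule depending only on $B$. This gives $45$ members of $\mathcal U[B]$, which together list $K$ tuples $y_1,\dots,y_K\in B^b$. A voter who ranks $y$ above all of these either ranks $y$ above $a(y)$ or ranks $a(y)$ above all of them. Each group has weight at most $1/4$. $\square$

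### A.3 Proof of Lemma 1

We use two standard results.

- The Sauer–Shelah lemma says that a family of VC dimension at most $d$ has at most $(n+1)^d$ traces on $n$ points.
- For such a family and $b$ independent draws from any distribution, the expected supremum of the difference between empirical and true probabilities, in absolute value, is at most $c_0\sqrt{d/b}$. Here $c_0$ is absolute (Vershynin, 2018, Theorem 8.3.23).

**Lemma A5.** *Suppose that Condition 1 holds and that $C_0$ is sufficiently large.*

*(i) Every state of Algorithm 1 has at most $M$ cells and at most $RM$ named hypotheses.*

*(ii) For every distribution $p$ on $S$, there is $y\in S^b$ with $|e_y(h)-\int\tilde\ell(h,z)\,dp(z)|\le\eta$ for all $h\in\mathcal H$.*

*(iii) We have $b,q,R\le(2d/\varepsilon)^{O(1)}$, $M\le(2d/\varepsilon)^{O(d)}$ and*
$$
D\ge1+\log\{4M/(\beta\rho)\}. \tag{S.3}
$$
*In particular, $0\le\Phi\le2D$.*

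*Proof.* Write $\tilde\ell=q^{-1}\sum_{j=1}^q\mathbf 1\{\ell\ge j/q\}$. A cell is determined by $q|W|$ of these indicators, and $|W|\le RKb$. This gives (i).

For (ii), apply the expected uniform deviation bound to each of the $q$ indicator classes and average over $j$. The resulting expectation is at most $c_0\sqrt{d/b}\le\eta$.

For (iii), put $x=2d/\varepsilon\ge2$. The definitions give $D\le C_0x^2$, $q\le4/\varepsilon$, $R=O(D/\varepsilon)$ and $b=O(dD^2/\varepsilon^4)$. Hence $qRKb+1\le c_1C_0^3x^{12}$ with $c_1$ absolute, and
$$
\log M\le d\{\log(c_1C_0^3)+12\log x\}.
$$
Since $D=C_0d\log x$, inequality (S.3) holds for a sufficiently large absolute $C_0$. Finally, $\sum_\alpha\psi(\nu_\alpha)\le u\log M+\psi(u)\le D$. $\square$

Fix $S$. Let $\mathcal H_S$ be the finite set of first elements of the cells of $S$. Since $W\subseteq S$, every cell of $W$ is a union of cells of $S$. For $y\in S^b$, so is each $G_\alpha(y)$. Hence $r_\alpha(y)\in\mathcal H_S$, and $m_\alpha(y)$ is attained in $\alpha\cap\mathcal H_S$.

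A *filling* of a weighting $\nu$ is a nonnegative measure $\mu$ on $\mathcal H_S$ with $\mu(\alpha)=\nu_\alpha$ for every cell $\alpha$. Its *loss at $z$* is
$$
\sum_{h\in F}\nu_h\tilde\ell(h,z)+\int\tilde\ell(h,z)\,d\mu(h).
$$
For $y\in S^b$, the average of this loss over the entries of $y$ is at least $L_\nu(y)$. Consequently,
$$
\text{if some filling has loss at most }a\text{ on all of }S,\text{ then }v_S(\nu)\le a. \tag{S.4}
$$
The converse holds up to $\eta$.

**Lemma A6.** *Every weighting $\nu$ has a filling with loss at most $v_S(\nu)+\eta$ on all of $S$.*

*Proof.* Given a distribution $p$ on $S$, choose $y$ as in Lemma A5(ii). Place the weight of each cell on a minimizer of $e_y$ in that cell. The average loss over $y$ is $L_\nu(y)\le v_S(\nu)$, so the average under $p$ is at most $v_S(\nu)+\eta$. The fillings form a polytope, and the minimax theorem finishes the proof. $\square$

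*Proof of Lemma 1.* We use the notation of Algorithm 1, so $u>\rho$. Let $(W',F')$ be the new state. For each old cell $\alpha$, choose $j(\alpha)$ with $h_\alpha=r_\alpha(y_{j(\alpha)})$, and put
$$
G_\alpha=G_\alpha(y_{j(\alpha)}),\qquad P_\alpha=\{h\in\alpha:h\prec h_\alpha\}.
$$
The set $G_\alpha$ is a union of cells of $W'$. It is disjoint from $P_\alpha$, because $h_\alpha$ is its first element. For every $y\in S^b$ we have $L_\nu(y)\le v$, and so
$$
\beta u\,\sigma(y)=v+\eta-L_\nu(y)>0. \tag{S.5}
$$

**Step 1: a filling that lies mostly in the sets $G_\alpha$.** Let $\mu_0$ be the filling given by Lemma A6. For $y\in S^b$, averaging its loss over $y$ gives
$$
\sum_\alpha\int_\alpha\{e_y(h)-m_\alpha(y)\}\,d\mu_0(h)\le v+\eta-L_\nu(y)=\beta u\,\sigma(y).
$$
The integrands are nonnegative. By Markov's inequality, $\sum_\alpha\mu_0\{\alpha\setminus G_\alpha(y)\}\le\beta u$. Summing over $y_1,\dots,y_K$ gives
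$$
\sum_\alpha\mu_0(\alpha\setminus G_\alpha)\le K\beta u=u/16 .
$$
Call a cell *good* if $\mu_0(G_\alpha)\ge\nu_\alpha/2$. Then
$$
\sum_{\alpha\text{ not good}}\nu_\alpha\le u/8. \tag{S.6}
$$

**Step 2: a filling with weight on early hypotheses.** Consider the polytope of pairs $(\mu',\mu'')$ of nonnegative measures on $\mathcal H_S$ such that:

- $\mu'+\mu''$ is a filling of $\nu$;
- $\mu'$ is supported on $\bigcup_\alpha(P_\alpha\cup\{h_\alpha\})$;
- $\mu'(\alpha)\le\beta\nu_\alpha$ for every $\alpha$, and $\mu'(\mathcal H_S)\ge\beta u/2$.

Given a distribution $p$ on $S$, choose $y$ as in Lemma A5(ii). By Theorem 5, the cells with $r_\alpha(y)\preceq h_\alpha$ have total weight at least $u/2$. In each such cell, let $\mu'$ place mass $\beta\nu_\alpha$ on $r_\alpha(y)$. In every cell, let $\mu''$ place the remaining weight on a minimizer of $e_y$.

This pair belongs to the polytope. By (S.5), the average loss of $\mu'+\mu''$ over $y$ is at most
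$$
L_\nu(y)+\beta u\,\sigma(y)=v+\eta .
$$
Its average under $p$ is therefore at most $v+2\eta$. By the minimax theorem, we can fix one pair in the polytope for which $\mu_1=\mu'+\mu''$ has loss at most $v+2\eta$ on all of $S$.

**Step 3: a better weighting.** Put $x_\alpha=\mu'(\{h_\alpha\})$ and $x=\sum_\alpha x_\alpha$. In each of two cases we construct a weighting $\nu'$ for the new state with
$$
v_S(\nu')\le v+2\eta,\qquad\Phi(\nu')\ge\Phi(\nu)+\beta\rho/8. \tag{S.7}
$$
We repeatedly use the subadditivity $\psi(a+a')\le\psi(a)+\psi(a')$.

*Case 1: $x\ge\beta u/4$.* Keep the old named weights, and add $x_\alpha$ to the named weight of $h_\alpha$. Give each cell of $W'$ its mass under $\mu_1-\sum_\alpha x_\alpha\delta_{h_\alpha}$. This measure is a filling of $\nu'$, with the same loss as $\mu_1$ has for $\nu$. So (S.4) gives the first inequality in (S.7).

By subadditivity and concavity, the entropy term of $\Phi(\nu')$ is at least
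$$
\sum_\alpha\psi(\nu_\alpha-x_\alpha)\ge\sum_\alpha\psi(\nu_\alpha)-\sum_\alpha\psi(x_\alpha)\ge\sum_\alpha\psi(\nu_\alpha)-x\log(M/x).
$$
Since $x\ge\beta\rho/4$, inequality (S.3) gives $\log(M/x)\le D-1$. The named term increases by $Dx$. Hence $\Phi(\nu')-\Phi(\nu)\ge x\ge\beta\rho/4$.

*Case 2: $x<\beta u/4$.* Now $\sum_\alpha\mu'(P_\alpha)\ge\beta u/4$. Since $\mu'(P_\alpha)\le\beta\nu_\alpha$, inequality (S.6) yields
$$
\sum_{\alpha\text{ good}}\mu'(P_\alpha)\ge\beta u/8 .
$$
Keep the old named weights, and give weight zero to newly named hypotheses. Give each cell of $W'$ its mass under $\bar\mu=(\mu_0+\mu_1)/2$. Again (S.4) gives the first inequality in (S.7).

Let $\alpha$ be good with $\nu_\alpha>0$, and put $s_\alpha=\bar\mu(G_\alpha)/\nu_\alpha$. Then
$$
s_\alpha\ge\frac14,\qquad1-s_\alpha\ge\frac{\mu'(P_\alpha)}{2\nu_\alpha},
$$
and the last quantity is at most $\beta/2\le1/4$. The binary entropy satisfies $\psi(s)+\psi(1-s)\ge2\min(s,1-s)$. Splitting $\alpha$ into $G_\alpha$ and its complement therefore increases the entropy term by
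$$
\nu_\alpha\{\psi(s_\alpha)+\psi(1-s_\alpha)\}\ge\mu'(P_\alpha).
$$
Further splitting, of this or any other cell, cannot decrease it. Hence $\Phi(\nu')-\Phi(\nu)\ge\beta u/8\ge\beta\rho/8$.

In both cases (S.7) holds, and
$$
J_S(\nu')-J_S(\nu)\ge\beta\rho/8-2\lambda\eta=\beta\rho/16.\qquad\square
$$

### A.4 Proof of Theorem 1

*Stability.* Every selector used in Algorithm 1 is stable. Each is determined by the previously selected sets, as are the stopping decision and the output. By Lemma A1, $\kappa$ is stable and the output is a function of $\kappa(S)$. A nonempty $S$ has nonempty $\kappa(S)$, so the convention for the empty set causes no conflict.

*Size.* The map $\tau$ in Step 1 has at most $(R+1)M$ coordinates, each taking at most $qb+1$ values. Therefore
$$
|\kappa(S)|\le(R+1)\big\{b(qb+1)^{(R+1)M}+46b\,3^M\big\}.
$$
The output has at most $RM+1$ atoms. Lemma A5(iii) gives both stated bounds.

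*Accuracy.* Let $\tilde v\le\operatorname{val}(S)$ be the value of $S$ for the rounded loss, and let $J_t$ be the maximum of $J_S$ in round $t$.

Initially there is one cell, $\Phi=0$, and $v_S=\max_{y\in S^b}\min_he_y(h)\le\tilde v$. Hence $J_0\ge-\lambda\tilde v$.

In any state, a filling together with the named weights is a probability measure on $\mathcal H$. Lemma A6 thus gives $v_S(\nu)\ge\tilde v-\eta$ for every weighting, and so
$$
J_t\le2D+\lambda\eta-\lambda\tilde v<3D-\lambda\tilde v .
$$
If round $R$ were reached, Lemma 1 would give $J_R\ge J_0+R\beta\rho/16\ge3D-\lambda\tilde v$, a contradiction. The algorithm therefore stops in some round $t<R$ with $u\le\rho$.

In that round $J_t\ge J_0$, which gives
$$
v\le\tilde v+2D/\lambda=\tilde v+\rho .
$$
For $z\in S$, the constant tuple $y=(z,\dots,z)$ shows that $\sum_{h\in F}\nu_h\tilde\ell(h,z)\le L_\nu(y)\le v$. Accounting for the uncommitted weight and the rounding,
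$$
\ell(\pi,z)\le v+u+\rho\le\operatorname{val}(S)+3\rho=\operatorname{val}(S)+\varepsilon.\qquad\square
$$

### A.5 Proof of Theorem 2

Apply Theorem 1 with $\ell\{h,(x,y)\}=\mathbf 1\{h(x)\ne y\}$ and $\varepsilon=1/3$. A nonempty realizable $S$ has value zero. At each of its examples, the correct label therefore has $\pi_{\kappa(S)}$-weight at least $2/3$. Predict the label of weight greater than $1/2$ where one exists, and $h_0(x)$ elsewhere. $\square$

### A.6 Proof of Theorem 3

The first lemma adapts Theorem 3.4 of Haghifam et al. (2021) to arbitrary arrays. A sequence of examples is identified with its set of entries.

**Lemma A7.** *Let $\kappa$ be a stable selector of size $s$, defined on all finite sets. If $A_n(S)$ is a function of $\kappa(S)$, then $\operatorname{CMI}(A_n)\le2s$.*

*Proof.* Fix $\tilde z$, write $A=A_n(\tilde z_U)$, and let $U^{(i)}$ be $U$ with its $i$th bit flipped. The chain rule and the independence of the bits give
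$$
I(A;U)\le\sum_iI(A;U_i\mid U_{-i})\le\sum_i\Pr\{A_n(\tilde z_U)\ne A_n(\tilde z_{U^{(i)}})\}.
$$
Call $i$ *essential for $U$* if the example chosen from pair $i$ lies in $\kappa(\tilde z_U)$ and is chosen from no other pair. At most $s$ indices are essential for $U$.

If $i$ is not essential for $U$, stability shows that deleting the $i$th entry leaves $\kappa$ unchanged. So flipping bit $i$ can change the output only if $i$ is essential for $U$ or for $U^{(i)}$. These two vectors have the same distribution, and the sum is at most $2s$. $\square$

*(a) implies (b) and (c).* Apply Theorem 1 to the classification loss with $\varepsilon=1/(k+1)$. For a selected set $B$, let
$$
T_B=\{z\in\mathcal Z:\ell(\pi_B,z)\le1/(k+1)\}.
$$
By the union bound, any $k$ or fewer examples of $T_B$ agree with some atom of $\pi_B$. By the definition of the dual Helly number, $T_B$ is realizable; this projection step is as in Bousquet et al. (2020). Output the first member of $\mathcal H$ that agrees with $T_B$.

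A realizable $S$ is contained in $T_{\kappa(S)}$, so this is a proper stable scheme of the stated size. It is defined on all finite sets, and Lemma A7 gives (c).

For the converses, note that in a closed class the dual Helly number is the supremum of the sizes of finite minimal unrealizable sets. Let $T=\{z_1,\dots,z_N\}$ be such a set, with $N\ge3$. A member of $\mathcal H$ that agrees with $T\setminus\{z_i\}$ errs on exactly one example of $T$, namely $z_i$.

*(b) implies (a).* Let the scheme have size $s$. A shattered set of $n$ points has $2^n$ labelings but at most $(2n+1)^s$ possible selected sets. This bounds the VC dimension.

For $i\ne j$, either $z_j\in\kappa(T\setminus\{z_i\})$ or $z_i\in\kappa(T\setminus\{z_j\})$. Otherwise stability would give both samples the output associated with $T\setminus\{z_i,z_j\}$, which is impossible. Counting pairs gives $\binom N2\le Ns$, so $N\le2s+1$.

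*(c) implies (a).* If $x_1,\dots,x_n$ are shattered, use the pairs $\{(x_i,0),(x_i,1)\}$. The output then determines $U$, so the CMI is at least $n$. This bounds the VC dimension.

Next put $r=\lceil\log(N-1)\rceil$. Form an array with one pair $(z_1,z_1)$ and, for each $i\ge2$, with $r$ copies of the pair $(z_i,z_1)$. The examples $z_2,\dots,z_N$ are absent from $\tilde z_U$ independently, each with probability $p=2^{-r}$, and
$$
\frac1{2(N-1)}<p\le\frac1{N-1}.
$$
The event $E$ that exactly one is absent has probability $(N-1)p(1-p)^{N-2}\ge1/(2e)$. Given $E$, the absent example is uniform among $N-1$ possibilities, and the output of a proper consistent learner identifies it. Since $E$ is determined by $U$,
$$
I(A;U)\ge\Pr(E)\log(N-1)\ge\frac{\log(N-1)}{2e}.
$$
A uniform bound on the CMI therefore bounds $N$. $\square$

### A.7 Proof of Theorem 4

Take $\ell\{f,(x,y)\}=|f(x)-y|$. The event $\ell\ge s$ is the union of $f(x)\ge y+s$ and $f(x)\le y-s$. Each of these two families has VC dimension at most $d$. For the second, take complements and note that strict and non-strict thresholds give the same pseudo-dimension.

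By the Sauer–Shelah bound $(en/d)^d$, valid for $n\ge d$, the unions have at most $(10e)^{2d}<2^{10d}$ traces on $10d$ points. So Condition 1 holds with $10d$ in place of $d$.

Apply Theorem 1 and set $f_B=\int f\,d\pi_B(f)$. By convexity, every $(x,y)\in S$ satisfies
$$
|f_{\kappa(S)}(x)-y|\le\ell\{\pi_{\kappa(S)},(x,y)\}\le\operatorname{val}(S)+\varepsilon .
$$
Point masses are admissible strategies, so $\operatorname{val}(S)\le\inf_{f\in\mathcal F}\max_{(x,y)\in S}|f(x)-y|$. $\square$
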